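# Probabilistically checkable proofs with sublinear redundancy and polylogarithmic query complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo, Kopparty and Sudan asked whether a probabilistically checkable proof (PCP) with sublinear query complexity can be only sublinearly longer than the classical proof. We show that it can, even with polylogarithmic query complexity. For any $K$, a satisfying assignment of a 3CNF formula of size $N$ becomes checkable with $\mathrm{poly}(K\log N)$ queries once $N/K$ bits are appended to it. In particular, satisfiability of circuits of size $S$ has PCPs of $(1+o(1))S$ bits with $\mathrm{polylog}\,S$ queries. With an adaptive verifier, the result extends to proofs whose steps refer to one another through pointers.

## 1. Introduction

After constructing their high-rate lifted codes, Guo, Kopparty and Sudan [GKS] called for "extremely efficient PCPs, where the difference between the length of the PCP and the length of the classical proof is sublinear, while allowing for sublinear query complexity." We construct such PCPs.

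For a circuit with $S$ inputs and gates in total, the classical proof of satisfiability lists the $S$ values. The table compares our bounds with the best earlier ones known to us.

| Source | Length in bits | Queries |
|---|---|---|
| Ben-Sasson and Sudan [BS], Dinur [Din] | $S\,\mathrm{polylog}\,S$ | $O(1)$ |
| The recent preprint [Hol] | $O(S\log S)$ | $O(1)$ |
| Ben-Sasson, Kaplan, Kopparty, Meir and Stichtenoth [BKKMS] (nonuniform) | $2^{O(1/\varepsilon)}S$ | $S^{\varepsilon}$ |
| **This paper** | $S+S^{1-\Omega(\varepsilon)}$ | $S^{\varepsilon}$ |
| **This paper**, for any constant $a$ | $S+S/\log^a S$ | $\mathrm{polylog}\,S$ |

Ron-Zewi and Rothblum [RR] obtained length close to the witness length for *interactive* oracle proofs. To our knowledge, no earlier non-interactive PCP for this problem had length $(1+o(1))S$ with $o(S)$ queries, or even length $O(S)$ with $S^{o(1)}$ queries.

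### 1.1 Results

Logarithms are to base 2. All constants hidden in $\mathrm{poly}(\cdot)$ are absolute.

**Theorem 1.** Let $\varphi$ be a 3CNF formula with $n$ variables and $M$ clauses, let $N=n+M$, and let $K\ge1$ be an integer. There is a uniform verifier, running in time $\mathrm{poly}(NK)$, with oracle access to an assignment $x\in\{0,1\}^n$ and an appendix $\pi$ of at most $N/K$ bits, such that:

1. If $x$ satisfies $\varphi$, then some $\pi$, computable in polynomial time, makes the verifier accept with probability 1.
2. If the verifier accepts $(x,\pi)$ with probability greater than $1/2$, then $\varphi$ has a satisfying assignment that differs from $x$ in at most $N/K$ positions.
3. The verifier tosses $O(\log N)$ coins and makes $\mathrm{poly}(K\log N)$ nonadaptive bit queries. Its decision is computed from the answers by a circuit of size $\mathrm{poly}(K\log N)$.

The last two rows of the table follow by writing a circuit as a 3CNF with $S$ variables and $O(S)$ clauses.

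In a formal derivation, each line cites earlier lines by number, so the positions to be compared depend on the proof itself. To cover this case, define a *rule of size $D$* to be a circuit with at most $D$ wires that has, besides Boolean gates, *lookup gates*. A lookup gate receives an address $a$ and returns $x_a$, or 0 if $a$ is out of range.

**Theorem 2.** Given $M$ rules of size $D$, call $x\in\{0,1\}^n$ *valid* if all the rules accept it. Let $N=n+M$ and $K\geq 1$. There is an adaptive polynomial-time verifier that uses an appendix of at most $N/K$ bits and makes $\mathrm{poly}(KD\log N)$ bit queries, with the following properties. Every valid $x$ has an appendix that is always accepted. If $(x,\pi)$ is accepted with probability greater than $1/2$, then $x$ differs from a valid string in at most $N/K$ positions.

So a formal proof with polylogarithmic-size lines and inference checks becomes checkable with polylogarithmically many queries after a $o(1)$ fraction is appended. The proof itself is left unchanged.

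**Polynomial dependence on $K$ is necessary in Theorem 1.** A nonadaptive verifier with $Q$ queries and an $L$-bit appendix gives a property tester with $Q(L+2)$ queries: sample $L+2$ runs, and accept if some appendix passes all of them (cf. [GR]). Some 3CNFs with $O(n)$ clauses need $\Omega(n)$ queries to test at constant distance [BHR]. Hence $Q(L+2)=\Omega(n)$ for these formulas.

**A consequence for hardness.** Assume the Strong Exponential Time Hypothesis. Then there is a constant $C$ such that, for systems of $n^C$ circuits of size $\log^C n$ on $n$ Boolean variables, no algorithm running in time $2^{(1-\varepsilon)n}$ distinguishes satisfiable systems from those in which at most half the circuits can be satisfied. To see this, sparsify a $k$-CNF [IPZ], convert each resulting formula to a 3CNF, and apply Theorem 1 with $K=\lceil\log n\rceil$. The auxiliary variables of the conversion are functions of at most $k$ bits of $x$, so they need not be stored.

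We do not optimize the polynomials, and we do not obtain linear length with a *constant* number of queries.

### 1.2 Method and credit

A standard PCP routes the assignment through $O(\log N)$ layers of a network and encodes each layer with a low-rate code whose codewords can be multiplied [PS, Mei]. Both steps lengthen the proof. We keep both steps but store the output of neither.

- Each layer is a rearrangement of bits of $x$, so it can be read from $x$.
- We construct a multiplicative locally testable code in which every codeword symbol can be computed locally from the message and a very short *hint*. The hints for all layers together have $o(N)$ bits.
- Spot checks show that the decoded layers violate few constraints. An expander sketch then excludes sparse violations. The sketch is short enough that a known quasilinear PCP of proximity can certify it.

The code combines the use of derivatives in multiplicity codes [KSY] with lines in a small-bias set of directions [BSVW]. Like the codes of [GKS], it is defined by its restrictions. Our testability proof follows the local-minimality method of [DELLM] (see also [PK]), together with the Polishchuk–Spielman argument [PS] adapted to multiplicities. Making a low-rate code locally computable from little extra data is close to an idea of Dvir [Dvi]. Multiplicative locally testable codes are also the subject of the recent preprint [Mul], which we do not use. Theorem 2 additionally uses Hellman's function inversion [Hel, FN], which was applied to searching implicit sets in [ACDI].

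### 1.3 Tools

Write $\delta(\cdot,\cdot)$ for relative Hamming distance and $X^g(p)=X(p+g)$ for translation. We use three published results.

**(F1) PCPs of proximity [BS, Din].** There is a nonadaptive polynomial-time verifier that is given a circuit of size $S$ and has oracle access to an input $y$ and a proof of $S\,\mathrm{polylog}\,S$ bits. It uses $O(\log S)$ coins and $O(1)$ queries. If the circuit accepts $y$, a polynomial-time computable proof is always accepted. If $y$ has relative distance more than $1/100$ from every accepted input, every proof is rejected with probability at least $1/2$.

**(F2) Small-bias sets [AGHP].** For all $k,\ell$, one can construct in time $\mathrm{poly}(k2^\ell)$ a multiset of $2^{2\ell}$ vectors in $\mathbb F_2^k$ on which every nontrivial character has mean at most $k/2^\ell$ in absolute value.

**(F3) Beneš networks [Ben].** Every permutation of $\mathbb F_2^\nu$ is a composition of $2\nu-1$ maps of the form $p\mapsto p+W(p)g$, where $g\in\mathbb F_2^\nu$ and $W:\mathbb F_2^\nu\to\{0,1\}$ satisfies $W^g=W$. The factorization can be found in time $\mathrm{poly}(2^\nu)$.

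## 2. A multiplicative locally testable code with short hints

### 2.1 Definition and properties

Fix a power of two $s\ge2^{20}$ and an integer $m$ with $2\le m\le s$. Put
$$q=s^3,\qquad r=800s,\qquad d=2sq,\qquad d'=801s^2,$$
$$\mathbb F=\mathbb F_{q^2},\qquad V=\mathbb F_q^m,\qquad \mathcal R=\mathbb F[z_1,z_2]/(z_1^r,z_2^r).$$
Split $\mathbb F_q$ into disjoint halves $A_1,A_2$, and let $\Omega=V\times A_1\times A_2$. A *word* is a function $w:\Omega\to\mathcal R$. Words are added and multiplied pointwise.

Let $v(\beta)=(1,\beta,\dots,\beta^{m-1})$. For $\alpha\in A_1\times A_2$, the vectors $v(\alpha_1)$ and $v(\alpha_2)$ are linearly independent. We abbreviate $t_1v(\alpha_1)+t_2v(\alpha_2)$ to $t\cdot v(\alpha)$.

Through each point $(a,\alpha)\in\Omega$ pass two *strands* in each *direction* $i\in\{1,2\}$. Let $1\le j\le4$.

- The strand of type P is obtained by varying $\alpha_i$. A function on it is *$j$-valid* if it equals $p(\alpha_i)$ for a polynomial $p$ over $\mathcal R$ of degree at most $jd'$.
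- The strand of type L is $\{(a+tv(\alpha_i),\alpha):t\in\mathbb F_q\}$. A function on it is *$j$-valid* if it equals $p(t+z_i)$ for a polynomial $p$ over $\mathbb F[z_{3-i}]/(z_{3-i}^r)$ of degree at most $jd$.

Let $\mathcal C_j$ be the $\mathbb F$-linear space of words that are $j$-valid on every strand. Then $\mathcal C_1\subseteq\dots\subseteq\mathcal C_4$.

For any word $w$ and any $(a,\alpha)$, the Chinese remainder theorem gives a unique polynomial $\Pi^w_{a,\alpha}\in\mathbb F[Z_1,Z_2]$, of degree less than $rq$ in each variable, with
$$\Pi^w_{a,\alpha}(t_1+z_1,t_2+z_2)=w(a+t\cdot v(\alpha),\alpha)\qquad\text{for all }t\in\mathbb F_q^2.$$
Choose a set $U\subset\mathbb F$ of $s$ elements in distinct cosets of $\mathbb F_q$, and sets $H_i\subset A_i$ of size $s^2$. Put $I=U^2\times H_1\times H_2$, so that $|I|=q^2$. The *message* of $w$ is the function
$$\mu(w):V\times I\to\mathbb F,\qquad \mu(w)(a,u,\alpha)=\Pi^w_{a,\alpha}(u).$$

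**Proposition 3.**

(a) Each $\mathcal C_j$ is invariant under translations by $V$. The map $\mu$ is linear and commutes with these translations.

(b) If $w\in\mathcal C_j$, $w'\in\mathcal C_k$ and $j+k\le4$, then $ww'\in\mathcal C_{j+k}$ and $\mu(ww')=\mu(w)\mu(w')$.

(c) Each entry of $\mu(w)$ depends on $q^2$ entries of $w$. For all words $w,w'$ we have $\delta(\mu(w),\mu(w'))\le q^3\delta(w,w')$.

(d) There is a map $\mathrm{Enc}$ that takes $X:V\times I\to\mathbb F$ and a hint $h$ of at most $35(m/s)|V||I|$ elements of $\mathbb F$, and outputs a word. Each output entry depends on a fixed set of $\mathrm{poly}(q)$ input entries. For every $X$ there is an $h$ with $\mathrm{Enc}(X,h)\in\mathcal C_1$ and $\mu(\mathrm{Enc}(X,h))=X$.

(e) The code $\mathcal C_4$ has relative distance at least $1/2$.

(f) There is a test that picks a uniform point of $\Omega$, reads $O(q^2)$ entries of $w$, and always accepts if $w\in\mathcal C_1$. If it rejects with probability $\eta\le q^{-2}$, then $w$ is within distance $5q^2\eta$ of $\mathcal C_1$.

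The local computations in (c), (d) and (f) are explicit linear algebra on $\mathrm{poly}(q)$ field elements, so they have circuits of size $\mathrm{poly}(q)$. The hint is found by interpolation in time $\mathrm{poly}(|V|)$.

*Proof of (a)–(c).* Part (a) is immediate from the definitions.

For (b), degrees add on each strand. For $w\in\mathcal C_j$, validity on the strands of type L implies that $\Pi^w_{a,\alpha}$ has degree at most $jd$ in each variable. Since $4d<rq$, uniqueness gives $\Pi^{ww'}_{a,\alpha}=\Pi^w_{a,\alpha}\Pi^{w'}_{a,\alpha}$.

For (c), the polynomial $\Pi^w_{a,\alpha}$ depends on $q^2$ entries of $w$. One entry of $w$ affects at most $q^2s^2\le q^3$ entries of $\mu(w)$, and $|\Omega|\le|V||I|$. ∎

### 2.2 Short hints: proof of (d)

Fix $X$. For each $(u,\alpha)\in I$, the points $a+u\cdot v(\alpha)$ with $a\in V$ form a translate of the grid $\mathbb F_q^m$. So there is a polynomial of degree less than $q$ in each of $m$ variables that takes the values $X(a,u,\alpha)$ at these points.

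The map $u\mapsto u^q-u$ is injective on $U$. We can therefore interpolate the coefficients of these polynomials to obtain one polynomial $F(\xi_1,\dots,\xi_m,y_1,y_2,\alpha_1,\alpha_2)$. It has degree less than $q$ in each $\xi_k$, less than $s$ in each $y_i$, and less than $s^2$ in each $\alpha_i$, and the polynomials
$$\Pi_{a,\alpha}(Z)=F\big(a+Z\cdot v(\alpha),\ Z_1^q-Z_1,\ Z_2^q-Z_2,\ \alpha_1,\ \alpha_2\big)$$
satisfy $\Pi_{a,\alpha}(u)=X(a,u,\alpha)$ on $V\times I$. They have three further properties.

1. $\Pi_{a+t\cdot v(\alpha),\alpha}(Z)=\Pi_{a,\alpha}(Z+t)$ for $t\in\mathbb F_q^2$. This holds because $Z_i^q-Z_i$ is invariant under translation by $\mathbb F_q$.
2. The degree in $Z_i$ is at most $m(q-1)+q(s-1)<(s+m)q\le d$.
3. For fixed $a$, the coefficient of $Z_1^{k_1}Z_2^{k_2}$ is a polynomial in $\alpha$ of degree less than $s^2+mk_i$ in $\alpha_i$. This holds because each coordinate of $v(\alpha_i)$ that enters a term brings a factor $Z_i$ with it.

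Define $w(a,\alpha)=\Pi_{a,\alpha}(z_1,z_2)\in\mathcal R$. By properties 1 and 2, $w$ is 1-valid on strands of type L, and $\Pi^w_{a,\alpha}=\Pi_{a,\alpha}$. By property 3 and $s^2+mr\le d'$, it is 1-valid on strands of type P. Thus $w\in\mathcal C_1$ and $\mu(w)=X$.

Enlarge $U$ to a set $U'$ of $s+m$ elements in distinct cosets of $\mathbb F_q$. Enlarge $H_i$ to $H_i'\subset A_i$ of size $s^2+2sm$. Let $I'=U'^2\times H_1'\times H_2'$, and consider the values $\Pi_{a,\alpha}(u)$ on $V\times I'$. Those on $V\times I$ form $X$. The others form the hint. The hint has the stated size, because
$$|I'|/|I|=(1+m/s)^2(1+2m/s)^2\le1+35m/s.$$

We recover any entry $w(a,\alpha)$ from these values in three steps.

- For $b\in V$ and $\beta\in H_1'\times H_2'$, property 1 shows that the stored data include the values of $\Pi_{b,\beta}$ on $(U'+\mathbb F_q)^2$. By property 2, interpolation gives $\Pi_{b,\beta}$.
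- By property 3, interpolation over $\beta\in H_1'\times H_2'$ gives the coefficient of $Z_1^{k_1}Z_2^{k_2}$ in $\Pi_{b,\alpha}$ for all $k_1,k_2<s+m$.
- Do this for the $q^2$ points $b=a+t\cdot v(\alpha)$. By property 1, we obtain $\Pi_{a,\alpha}$ modulo $\big((Z_1-t_1)^{s+m},(Z_2-t_2)^{s+m}\big)$ for every $t\in\mathbb F_q^2$. By property 2, the Chinese remainder theorem gives $\Pi_{a,\alpha}$, and hence $w(a,\alpha)$.

These are fixed linear operations on $\mathrm{poly}(q)$ stored values. Applied to an arbitrary pair $(X,h)$, they define $\mathrm{Enc}(X,h)$. ∎

### 2.3 Grids and an agreement lemma

For $\theta\in\{\mathrm P,\mathrm L\}^2$, a *grid of type $\theta$* is obtained from a point by moving along strands of type $\theta_1$ in direction 1 and of type $\theta_2$ in direction 2. For the types PP, LP, PL and LL, a grid has coordinates $(\alpha_1,\alpha_2)$, $(t_1,\alpha_2)$, $(\alpha_1,t_2)$ and $(t_1,t_2)$ respectively.

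So a grid is a product $S_1\times S_2$ of size at most $q^2$, and its rows and columns are its strands. Every point lies in one grid of each type. Every strand belongs to exactly two grids. Fix $j\le4$, and call a function on a grid *valid* if it is $j$-valid on all strands of that grid.

Both strand types have a common description. On a strand of direction $i$ indexed by $t\in S_i$, the valid functions correspond to the tuples $(p\bmod f_t)_{t\in S_i}$ with $\deg p\le k_i$. Here $p$ has coefficients in $\mathbb F[z_{3-i}]/(z_{3-i}^r)$, the moduli $f_t\in\mathbb F[X]$ are pairwise coprime of degree $r$, and
$$k_i\le r|S_i|/100. \tag{1}$$

- For type L, take $f_t=(X-t)^r$ and identify $z_i^l$ with $(X-t)^l$. Then $k_i=jd\le rq/100$.
- For type P, take $f_t=X^r-t$ and identify $z_i^l$ with $X^l$ for $l<r$. The function $\sum_{l<r}z_i^lp_l(t)$ corresponds to $p=\sum_{l<r}X^lp_l(X^r)$. Then $k_i=r(jd'+1)-1\le rq/200$, since $s\ge2^{20}$.

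By (1), a nonzero valid function on a strand is nonzero on at least a $0.99$ fraction of it.

**Lemma 4.** Let $C_0=2\cdot10^4$. Suppose a valid function is given on each strand of a grid, and the two values given at a point disagree at an $\eta$ fraction of the points. Then there is a valid function on the grid with $\rho_1+\rho_2\le C_0\eta$, where $\rho_i$ is the fraction of direction-$i$ strands on which it differs from the given function.

*Proof.* We may assume $\eta\le10^{-4}$. Let $n_i=r|S_i|$. Denote the moduli of the two directions by $f_t(X)$ and $g_u(Y)$, and their products by $f$ and $g$. The symbol at $(t,u)$ is identified with an element of $\mathbb F[X,Y]/(f_t,g_u)$.

By the Chinese remainder theorem, the functions given in direction 2 are the residues of one polynomial $R$ with $\deg_YR\le k_2$. Those given in direction 1 are the residues of one polynomial $C$ with $\deg_XC\le k_1$. Call $(t,u)$ *bad* if $R-C\notin(f_t,g_u)$.

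*An error locator.* There is a nonzero polynomial $E$ of bidegree at most $(n_1/100,n_2/100)$ that lies in $(f_t,g_u)$ for every bad pair. Indeed, there are more than $n_1n_2/10^4$ unknown coefficients and only $\eta n_1n_2$ linear conditions. Then $E(R-C)\in(f,g)$.

The remainder of $ER$ modulo $f$ and the remainder of $EC$ modulo $g$ are congruent modulo $(f,g)$, and both have $X$-degree below $n_1$ and $Y$-degree below $n_2$. So they are the same polynomial $P$, and
$$\deg_XP\le\deg_XE+k_1,\qquad \deg_YP\le\deg_YE+k_2.$$

*Divisibility.* We claim that $E$ divides $P$. Let $G=\gcd(E,P)$, and write $E=GE'$ and $P=GP'$. If $E'$ has bidegree $(e_1,e_2)$, then $P'$ has bidegree at most $(e_1+k_1,e_2+k_2)$.

Suppose $E'$ is not constant. By symmetry we may assume $e_2/n_2\ge e_1/n_1$, so $e_2\ge1$. The polynomial $f'=f/\gcd(f,G)$ has degree at least $0.99n_1$ and divides $P'-E'R$.

Form the square matrix over $\mathbb F[X]$ whose rows list the $Y$-coefficients of
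$$Y^lE'\quad(0\le l<e_2+k_2)\qquad\text{and}\qquad Y^lP'\quad(0\le l<e_2).$$
Its determinant is nonzero. Otherwise $E'$, which is coprime to $P'$ in $\mathbb F(X)[Y]$, would divide a nonzero polynomial of $Y$-degree less than $e_2$.

Each $Y^lE'R$ with $l<e_2$ is an $\mathbb F[X]$-combination of the rows of the first kind. Subtracting it from $Y^lP'$ makes that row divisible by $f'$. Hence $f'^{\,e_2}$ divides the determinant. Comparing degrees gives
$$0.99\,n_1e_2\le(e_2+k_2)e_1+e_2(e_1+k_1)\le0.04\,n_1e_2,$$
where we used $e_1,k_1\le n_1/100$ and $k_2e_1\le n_2e_1/100\le n_1e_2/100$. This contradiction proves the claim.

So $P=EQ$, where $Q$ has bidegree at most $(k_1,k_2)$. The residues of $Q$ form a valid function on the grid.

*Counting strands.* The polynomial $g'=g/\gcd(g,E)$ has degree at least $0.99n_2$ and divides $C-Q$. Suppose $R-Q$ is nonzero modulo $f_t$. Its remainder modulo $f_t$ has $Y$-degree at most $0.01n_2$. This remainder is divisible by $\gcd(g_u,g')$ whenever $(t,u)$ is not bad.

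These gcds are pairwise coprime, each has degree at most $r$, and over all $u$ their degrees sum to $\deg g'$. So $(t,u)$ is bad for at least a $0.98$ fraction of the $u$. This gives $\rho_2\le\eta/0.98$, and symmetrically $\rho_1\le\eta/0.98$. ∎

### 2.4 Distance and testability

Norms and inner products refer to the uniform measure on $\Omega$. Let $\mathsf A_{i,\tau}$ be the operator that averages over strands of direction $i$ and type $\tau$. Put $\lambda=\sqrt{2m/q}<2\cdot10^{-6}$.

**Lemma 5.** Let $f,f':\Omega\to\mathbb R_{\ge0}$ be constant on the direction-$i$ strands of type P and of type L respectively. Let $M(f)$ be the largest mean of $f$ on a slice of $\Omega$ where $\alpha_{3-i}$ is fixed. Then
$$\langle f,f'\rangle\le\lambda\|f\|\|f'\|+M(f)\,\mathbb Ef'\le\lambda\|f\|\|f'\|+q\,\mathbb Ef\,\mathbb Ef'.$$

*Proof.* Expand $f(a,\alpha)=\sum_{\xi\in V}f_\xi(\alpha)(-1)^{\mathrm{Tr}\langle\xi,a\rangle}$, where $\mathrm{Tr}$ is the trace to $\mathbb F_2$. Expand $f'$ likewise. Then $f_\xi$ does not depend on $\alpha_i$, and $f'_\xi(\alpha)=0$ unless $\langle\xi,v(\alpha_i)\rangle=0$.

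For $\xi\ne0$, this equation has fewer than $m$ roots, which is at most a $\lambda^2$ fraction of $A_i$. So $\mathbb E[f_\xi f'_\xi]\le\lambda\|f_\xi\|\|f'_\xi\|$. By Cauchy–Schwarz and Parseval, these terms sum to at most $\lambda\|f\|\|f'\|$. The term $\xi=0$ is at most $M(f)\,\mathbb Ef'$. Finally, $M(f)\le q\,\mathbb Ef$ because there are $q/2$ slices. ∎

*Proof of (e).* Let the support $S$ of a nonzero codeword have density $\sigma$. The functions $f=\mathsf A_{1,\mathrm P}1_S$ and $f'=\mathsf A_{1,\mathrm L}1_S$ are at least $0.99$ on $S$. If $S$ has density $\sigma'$ in a slice with $\alpha_2$ fixed, then the direction-2 strands of type P through that slice show that $\sigma\ge0.99\sigma'$. Hence $M(f)\le\sigma/0.99$. Lemma 5 gives $0.98\sigma\le\lambda\sigma+\sigma^2/0.99$, so $\sigma\ge1/2$. ∎

*Proof of (f).* Take $j=1$. The test picks a random point and checks that $w$ is valid on the four grids through it. Suppose it rejects with probability $\eta\le q^{-2}$.

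Give each grid a valid *opinion*: the restriction of $w$ if that is valid, and zero otherwise. A strand is *disputed* if the opinions of its two grids differ on it. Let $D_{i,\tau}(\omega)\in\{0,1\}$ indicate that the strand of direction $i$ and type $\tau$ through $\omega$ is disputed. Put $\rho=\sum_{i,\tau}\mathbb ED_{i,\tau}$. Initially $\rho\le4\eta$.

While some grid can lower $\rho$ by adopting another valid opinion, let it do so. Since $\rho|\Omega|$ is an integer, the process stops after at most $4\eta|\Omega|$ changes. If $\rho=0$ at the end, the opinions agree everywhere and define a word of $\mathcal C_1$. Its distance from $w$ is at most $\eta+4q^2\eta\le5q^2\eta$. It remains to show that $\rho=0$ at the end.

For a type $\theta$, define
$$h_\theta=\mathsf A_{2,\theta_2}D_{1,\theta_1}+\mathsf A_{1,\theta_1}D_{2,\theta_2}.$$
On each grid of type $\theta$, this function is constant and equals the sum of the fractions of disputed strands in the two directions. Also $\mathbb Eh_\theta\le\rho$.

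Let a bar exchange P and L. Fix a grid of type $\theta$, and give each of its strands the opinion of the other grid containing that strand. At a point $\omega$, the two resulting values come from the grids of types $(\theta_1,\bar\theta_2)$ and $(\bar\theta_1,\theta_2)$. If they differ, one of them differs from the opinion of the grid of type $(\bar\theta_1,\bar\theta_2)$ at $\omega$. In that case $D_{1,\bar\theta_1}(\omega)+D_{2,\bar\theta_2}(\omega)\ge1$.

No change of opinion lowers $\rho$, so Lemma 4 gives the pointwise bound
$$h_\theta\le C_0\,\mathsf A_{1,\theta_1}\mathsf A_{2,\theta_2}\big(D_{1,\bar\theta_1}+D_{2,\bar\theta_2}\big)\le C_0\big(\mathsf A_{1,\theta_1}h_{(\bar\theta_1,\theta_2)}+\mathsf A_{2,\theta_2}h_{(\theta_1,\bar\theta_2)}\big).$$
Here the two averaging operators commute, since their product in either order is the average over the grid.

Let $H=\max_\theta\|h_\theta\|$. Taking the inner product with $h_\theta$ and applying Lemma 5 gives
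$$\|h_\theta\|^2\le C_0\big(\langle h_\theta,h_{(\bar\theta_1,\theta_2)}\rangle+\langle h_\theta,h_{(\theta_1,\bar\theta_2)}\rangle\big)\le2C_0(\lambda H^2+q\rho^2).$$
Since $2C_0\lambda\le1/2$, we obtain
$$H^2\le4C_0q\rho^2. \tag{2}$$

On a grid of type $\theta$, the functions $D_{1,\theta_1}$ and $D_{2,\theta_2}$ depend on different coordinates. So the mean of their product is the product of their means, which is at most $h_\theta^2$. Therefore
$$\langle D_{1,\theta_1},D_{2,\theta_2}\rangle\le H^2. \tag{3}$$

Choose $(i,\tau)$ with $\mathbb ED_{i,\tau}\ge\rho/4$. On a disputed strand, the two opinions differ at a $0.99$ fraction of the points or more. At each such point a second strand is disputed, because the four grids through the point form a cycle in which consecutive grids share a strand. Using Lemma 5, (2) and (3), we get
$$0.99\,\frac\rho4\le\langle D_{i,\tau},D_{i,\bar\tau}\rangle+\sum_{\tau'}\langle D_{i,\tau},D_{3-i,\tau'}\rangle\le\lambda\rho+(1+8C_0)q\rho^2.$$
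So either $\rho=0$ or $\rho\ge10^{-6}/q$. The second case is impossible, since $\rho\le4/q^2$ and $q\ge2^{60}$. ∎

## 3. Proof of Theorem 1

### 3.1 Parameters

Let $c_0$ and $c_1$ be large absolute integer constants, fixed in Section 3.4. Let $s$ be the least power of two with $s\ge c_0K^2\log^4N$. Then $q=s^3=\mathrm{poly}(K\log N)$. Choose $\nu$ with $4N\le2^\nu<8N$.

If $2^\nu<q^{c_1+4}$, the verifier simply reads all of $x$. Otherwise choose $m\ge2$ such that
$$B:=2^\nu/q^{m+2}\in[q^{c_1},q^{c_1+1}).$$
Then $m\le\nu\le s$, so Section 2 applies.

Let $\mathcal B$ be an $\mathbb F_2$-vector space of size $B$, and give $I$ any $\mathbb F_2$-vector space structure. The set of *slots* $\mathcal S=\mathcal B\times V\times I$ is an $\mathbb F_2$-vector space of dimension $\nu$. A *table* is a function $X:\mathcal S\to\mathbb F$. Its *columns* are the functions $X_c=X(c,\cdot,\cdot)$ for $c\in\mathcal B$.

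An *array* is a tuple $w=(w_c)_{c\in\mathcal B}$ of words. We write $\mu(w)$ for the table with columns $\mu(w_c)$. For $g\in\mathcal B\times V$ we have $\mu(w^g)=\mu(w)^g$.

### 3.2 The formula as equations between tables

Repeat literals so that every clause has exactly three. Fix independent vectors $e_1,e_2\in\mathcal B$. Give the $k$-th clause its own coset $p_k+\langle e_1,e_2\rangle$ of slots, and place its literals at $p_k$, $p_k+e_1$ and $p_k+e_2$. Give each variable one further slot. This is possible because $|\mathcal S|\ge4N$. The remaining slots are blank.

Let $W_0$ be the indicator of the slots $p_k$. At a slot holding a literal, let $Y$ be the value of the variable that makes the literal true. Let $Y=0$ elsewhere.

Let $\psi$ be a permutation of $\mathcal S$ that fixes the blank slots and, for each variable, moves all its slots in a single cycle. By (F3), $\psi=\psi_1\circ\dots\circ\psi_T$ with $T=2\nu-1$ and $\psi_\ell(p)=p+W_\ell(p)g_\ell$.

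Consider the following equations in unknown tables $X_0,\dots,X_{T-1}$, where $X_T$ stands for $X_0$:
$$W_0\prod_{g\in\{0,e_1,e_2\}}(X_0+Y)^g=0, \tag{4}$$
$$X_\ell+X_{\ell-1}+W_\ell X_{\ell-1}=(W_\ell X_{\ell-1})^{g_\ell}\qquad(1\le\ell\le T). \tag{5}$$
The characteristic is 2 and $W_\ell^{g_\ell}=W_\ell$, so (5) says that $X_\ell=X_{\ell-1}\circ\psi_\ell$.

For an assignment $x$, let $X_0[x]$ hold the value of each variable in all its slots, and 0 in the blank slots. Put $X_\ell[x]=X_{\ell-1}[x]\circ\psi_\ell$. Every entry of these tables is either zero or a bit of $x$ at a position known to the verifier. If $x$ satisfies $\varphi$, the tables solve (4) and (5).

Conversely, every solution has $X_0=X_0\circ\psi$, so $X_0$ is constant on the slots of each variable. Set the variable to 1 if that constant is 1, and to 0 otherwise. By (4), every clause has a literal at whose slot $X_0=Y$. So this *rounded assignment* satisfies $\varphi$.

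### 3.3 A sketch that detects sparse tables

By (F2), there are vectors $\tau_c\in V$, indexed by $c\in\mathcal B$, with bias at most
$$\beta=\frac{\log|V|}{2^{\lfloor(\log B)/2\rfloor}},\qquad\text{where}\quad B^{-1/2}\le\beta\le2\nu B^{-1/2}.$$
If $\log B$ is odd, we take each vector twice.

Put $\kappa=2\beta B$. Identify $\mathcal B$ with the field of size $B$, and expand each entry of the Vandermonde matrix $(c^l)_{0\le l<\kappa,\;c\in\mathcal B}$ as a binary column. This gives a binary matrix $\Lambda$ with $\kappa\log B$ rows. Any $\kappa$ of its columns are independent over $\mathbb F_2$, and hence over $\mathbb F$.

For each row $l$ of $\Lambda$ and each $\epsilon\in\{0,1\}$, define the *sketch*
$$\Sigma X=\sum_{c\in\mathcal B}\Lambda_{lc}\,X_c^{\,\epsilon\tau_c}.$$
The same formula maps an array to a word, and $\mu(\Sigma w)=\Sigma\mu(w)$. It maps an array of words of $\mathcal C_4$ to a word of $\mathcal C_4$. The number of sketches is $2\kappa\log B\le8\nu^2\sqrt B\le q\sqrt B$.

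The next lemma is the usual distance bound for expander codes [SS].

**Lemma 6.** If all sketches of a nonzero table $\Delta$ vanish, then $\Delta$ is nonzero on at least a $1/(Bq^2)$ fraction of the slots.

*Proof.* Fix $i\in I$ with $\Delta(\cdot,\cdot,i)\ne0$. Regard $(c,a)$ as an edge from the left vertex $a$ to the right vertex $a+\tau_c$, labelled by $\Delta(c,a,i)$. This bipartite graph has normalized second singular value at most $\beta$.

The sketches vanish, so the labels at each vertex form a vector in $\ker\Lambda$. Hence each vertex meets either no nonzero edge or more than $2\beta B$ of them. If the nonzero edges have density $\sigma$, they therefore touch at most a $\sigma/(2\beta)$ fraction of the vertices on each side. The expander mixing lemma gives
$$\sigma\le\Big(\frac{\sigma}{2\beta}\Big)^2+\beta\cdot\frac{\sigma}{2\beta}.$$
Thus $\sigma\ge2\beta^2\ge1/B$. The claim follows since $|I|=q^2$. ∎

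### 3.4 The appendix

**First part.** The appendix contains a hint $h_{\ell,c}$ for each $0\le\ell<T$ and $c\in\mathcal B$. Together with $x$, the hints define arrays $w_\ell$ by
$$w_{\ell,c}=\mathrm{Enc}\big(X_\ell[x]_c,\,h_{\ell,c}\big),\qquad w_T=w_0.$$
These arrays are not stored. The verifier can compute any entry of them with $\mathrm{poly}(q)$ nonadaptive queries.

The tables $W_\ell$ and $Y$ depend only on $\varphi$. Using Proposition 3(d), the verifier computes arrays $\hat W_\ell$ and $\hat Y$ of words of $\mathcal C_1$ that have these tables as messages.

Write $g_\ell=g_\ell'+\iota_\ell$ with $g'_\ell\in\mathcal B\times V$ and $\iota_\ell\in I$. Put $\iota_0=0$, and define the arrays
$$G_0=\hat W_0\prod_{g\in\{0,e_1,e_2\}}(w_0+\hat Y)^g,\qquad G_0'=0,$$
$$G_\ell=w_\ell+w_{\ell-1}+\hat W_\ell w_{\ell-1},\qquad G'_\ell=(\hat W_\ell w_{\ell-1})^{g'_\ell}\qquad(1\le\ell\le T).$$
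Suppose all $w_{\ell,c}$ lie in $\mathcal C_1$. By Proposition 3(a,b), these arrays then consist of words of $\mathcal C_4$. Moreover, the tables $\mu(w_\ell)$ solve (4) and (5) if and only if
$$\mu(G_\ell)=\mu(G'_\ell)^{\iota_\ell}\qquad(0\le\ell\le T). \tag{6}$$

**Second part.** Encode the symbols of $\mathcal R$ by an explicit binary linear code of length $\mathrm{poly}(q)$ and relative distance at least $1/4$. A Reed–Solomon code concatenated with the Hadamard code will do.

Let $\Gamma_\ell$ be a circuit that accepts exactly the symbol-by-symbol encodings of pairs of words $(y,y')$ such that
$$y,y'\in\mathcal C_4\qquad\text{and}\qquad\mu(y)=\mu(y')^{\iota_\ell}.$$
It checks every symbol, every strand and every message entry, so it has size $|V|\,\mathrm{poly}(q)$. For each $\ell$ and each sketch $\Sigma$, the appendix contains a proof from (F1) that $\Gamma_\ell$ accepts the encoding of $(\Sigma G_\ell,\Sigma G'_\ell)$.

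**Length.** The number of bits in the first part is at most
$$T\cdot35\,\frac ms\,|\mathcal S|\log|\mathbb F|=O\Big(\frac{N\log^2N}{\sqrt s}\Big).$$
This is at most $N/(2K)$ when $c_0$ is large enough.

The second part consists of at most $(T+1)q\sqrt B$ proofs, each of $|V|\,\mathrm{poly}(q)$ bits; here we use $\log N\le q$. So its length is at most $q^{c_2}\sqrt B\,|V|\le q^{c_2}|\mathcal S|/\sqrt B$, for an absolute integer $c_2$ that does not depend on $c_1$. Take $c_1=2c_2+2$. The length is then at most $8N/q\le N/(2K)$.

### 3.5 The verifier

One *round* runs all of the following tests, using the same $O(\log N)$ random bits for each.

1. For every $\ell$ and $c$, run the test of Proposition 3(f) on $w_{\ell,c}$.
2. For every $\ell$ and $\Sigma$, run the verifier of (F1) for $\Gamma_\ell$ on the encoding of $(\Sigma G_\ell,\Sigma G'_\ell)$.
3. For every $\ell$, check (6) at a uniformly random slot.
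4. Check that $\mu(w_0)=X_0[x]$ at a uniformly random slot.

Let $\eta=q^{-c_1-10}$. The verifier runs $2/\eta$ rounds on pairwise independent random strings, and accepts if every test passes. This takes $O(\log N)$ coins.

Since $B=\mathrm{poly}(q)$, there are $\mathrm{poly}(q)$ tests. Each is computed by a circuit of size $\mathrm{poly}(q)$ from nonadaptively chosen bits of $(x,\pi)$. This proves part 3 of the theorem.

If $x$ satisfies $\varphi$, use the hints from Proposition 3(d). Then (6) holds, and applying $\Sigma$ to it shows that $\Gamma_\ell$ accepts every sketched pair. With the honest proofs from (F1), all tests pass. This proves part 1.

### 3.6 Soundness

Suppose $(x,\pi)$ is accepted with probability greater than $1/2$. By Chebyshev's inequality, a single round rejects with probability at most $\eta$. The same then holds for each individual test.

By test 1, each $w_{\ell,c}$ is within distance $\delta_0=5q^2\eta$ of a word $w^*_{\ell,c}\in\mathcal C_1$. Define $G_\ell^*$ and $G_\ell'^*$ from the arrays $w_\ell^*$ by the formulas of Section 3.4. They consist of words of $\mathcal C_4$. Each word of $G_\ell$ or $G'_\ell$ involves at most three of the words $w_{\ell',c}$, so it is within $3\delta_0$ of its starred version.

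Fix $\ell$, and let
$$\Delta=\mu(G^*_\ell)-\mu(G'^*_\ell)^{\iota_\ell}.$$

*All sketches of $\Delta$ vanish.* Fix $\Sigma$. By test 2, the encoding of $(\Sigma G_\ell,\Sigma G'_\ell)$ is within $1/100$ of the encoding of a pair $(y,y')$ accepted by $\Gamma_\ell$. The binary code has distance at least $1/4$, so $\delta(y,\Sigma G_\ell)\le0.08$. Therefore
$$\delta(y,\Sigma G^*_\ell)\le0.08+3B\delta_0<1/2.$$
Both words lie in $\mathcal C_4$, so $y=\Sigma G_\ell^*$ by Proposition 3(e). Likewise $y'=\Sigma G'^*_\ell$. It follows that $\Sigma\Delta=\mu(y)-\mu(y')^{\iota_\ell}=0$.

*The table $\Delta$ is sparse.* By test 3 and Proposition 3(c), the fraction of slots where $\Delta\neq0$ is at most
$$\eta+6q^3\delta_0\le q^6\eta=q^{-c_1-4}<\frac1{Bq^2}.$$

Lemma 6 now gives $\Delta=0$. This holds for every $\ell$, so the tables $\mu(w_\ell^*)$ solve (4) and (5). Their rounded assignment $x^*$ satisfies $\varphi$.

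By test 4 and Proposition 3(c), the table $\mu(w_0^*)$ differs from $X_0[x]$ in at most $(\eta+q^3\delta_0)|\mathcal S|\le N/K$ slots. Every variable has a slot, so $x^*$ differs from $x$ in at most $N/K$ positions. This proves part 2 and completes the proof of Theorem 1. ∎

## 4. Proofs with pointers

We check lookups by sorting, as is standard. There is no room to store the sorted lists, so we replace them by a short index.

**Lemma 7.** Let $N_0$ and $R$ be powers of two. For every list of $N_0$ distinct keys there is an index of $O(N_0\log^2N_0/R)$ bits with the following property. The key of any given rank can be found with $\mathrm{poly}(R\log N_0)$ adaptive queries to the keys and to bits of the index.

*Proof.* If $N_0<16R^4$, read all the keys. Otherwise cut the sorted list into $N_1=N_0/R$ consecutive buckets of size $R$. Store the position of the least key of each bucket. By binary search, we can then compute the bucket $f(j)$ of the key at position $j$. It suffices to be able to list $f^{-1}(u)$ for any bucket $u$.

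A *chain table* is built from a $2R$-wise independent function $g:[N_1]\to[N_0]$ and $C=N_1/(16R^2)$ independent uniform starting buckets. From each start $u_0$, form the chain $u_0,\dots,u_R$ with $u_{i+1}=f(g(u_i))$. Keep the chains that meet no other chain. Store the seed of $g$ and the pairs $(u_R,u_0)$ of the kept chains, in sorted order. Since $C\ge R$, this takes $O(C\log N_0)$ bits. The table *covers* $j$ if $j=g(u_i)$ for some $i<R$ on a kept chain.

Fix $j$, one of the chains, and $i<R$. Consider the event that $g(u_i)=j$, the chain has distinct vertices, and no other chain meets it. Suppose first that $g$ is fully random.

- Since $f$ is exactly $R$-to-one, each newly generated vertex is uniform. So the first two conditions hold with probability at least $N_0^{-1}\big(1-\binom{R+1}2/N_1\big)\ge15/(16N_0)$.
- Given such a chain, another specified chain meets it with probability at most $(R+1)^2/N_1$. The sum over all other chains is at most $1/4$.

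So the event has probability at least $1/(2N_0)$. Each term in this estimate involves at most $2R$ evaluations of $g$, so $2R$-wise independence suffices.

For fixed $j$, these $CR$ events are disjoint, because each one specifies the unique occurrence of $f(j)$ among all the chains. Hence a chain table covers $j$ with probability at least $CR/(2N_0)=1/(32R^2)$. It follows that some collection of $O(R^2\log N_0)$ chain tables covers every position. Its total size is $O(N_0\log^2N_0/R)$ bits.

To list $f^{-1}(u)$, do the following in each chain table. Compute $(f\circ g)^i(u)$ for $0\le i<R$, and look up each value among the stored endpoints. For each match, recompute the chain from its start, and collect the values $j=g(u_i)$ with $f(j)=u$. This finds every covered element of $f^{-1}(u)$ within the stated number of queries. ∎

*Proof of Theorem 2.* Pad $x$ with constant zeros to fill its address space, which has fewer than $2n$ addresses. We build an ordinary circuit whose inputs are $x$ and a claimed answer for every lookup gate.

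The circuit evaluates the rules using the claimed answers and checks that they all accept. It forms a record (address, serial number, bit) for every position of $x$ and for every lookup. Dummy lookups pad the number of records to a power of two $N_0=O(ND)$. The circuit sorts the records with Batcher's odd–even mergesort [Bat], and checks that adjacent records with equal addresses have equal bits.

This circuit accepts exactly when all claimed answers are correct and $x$ is valid. Let $\varphi$ be its 3CNF, with one variable for each input and gate. Its size is $N^*\le N\,\mathrm{poly}(D\log N)$.

We show that, for valid $x$, every variable of the corresponding satisfying assignment can be computed locally from $x$ and a short index. An unsorted record, or a wire inside a rule, takes at most $D$ queries to $x$. For each level $\ell\le\log N_0$, apply Lemma 7 to the keys
$$\big(\lfloor j/2^\ell\rfloor,\ \text{record number }j\big),\qquad 0\le j<N_0.$$
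This gives random access to the sorted version of every dyadic block of records. For a suitable $R=\mathrm{poly}(KD\log N)$, all these indices together have at most $N/(2K)$ bits.

Batcher's network merges two sorted blocks by recursively merging their even-indexed entries, recursively merging their odd-indexed entries, and applying one layer of comparators. So every comparator input is either an entry of a sorted block, or an entry of specified rank in the merge of two arithmetic subsequences of sorted blocks. Binary search finds such an entry with $O(\log^2N_0)$ accesses to the sorted blocks. Every wire inside a comparator, or inside a check of adjacent records, is a function of two records. The wires of the final conjunction all equal 1. Thus every variable of $\varphi$ can be computed with $\mathrm{poly}(KD\log N)$ queries.

For arbitrary $x$ and arbitrary indices, run the same deterministic procedures, returning 0 if a procedure fails or exceeds its resource bound. This always defines an assignment to $\varphi$ that extends $x$. Run the verifier of Theorem 1 on this assignment, with parameter $\lceil2KN^*/N\rceil$.

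The indices and the appendix from Theorem 1 together have at most $N/K$ bits. Completeness follows from the local computation above. If the verifier accepts with probability greater than $1/2$, then the assignment is within $N/K$ positions of one that satisfies $\varphi$. The $x$-part of that satisfying assignment is valid. ∎
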